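\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Alg}{\mathbb A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
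\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\e}{\varepsilon}
\newcommand{\mr}{M_{m,n}}

\title[A Roth-type theorem for uniform approximation]{A Roth-type theorem for uniform Diophantine approximation in semialgebraic norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu$ be a norm on $\R^{m+n}$ defined by polynomial inequalities with algebraic coefficients. We show that if $m/n\notin\{\frac12,1,2\}$, then for every real algebraic $m\times n$ matrix and every $\e>0$ the optimal form of Dirichlet's Theorem in the norm $\nu$ can be improved by the factor $1-t^{-\e}$. Among algebraic vectors the only possible exceptions are quadratic irrationals and bases of complex cubic fields, and both kinds occur. For the Euclidean norm we determine the exceptions in every dimension. We also answer a question of Kleinbock and Rao on Dirichlet's Theorem at the critical function. It holds for all real matrices when $\nu$ is as above and strictly convex, but fails for some smooth norms on the plane. The main tool is a nonlinear form of the Subspace Theorem. It describes the Zariski closure of any sequence of reduced bases along an algebraic trajectory in the space of lattices, together with the sizes and common divisors of polynomial values on such a sequence.
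\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Dirichlet's Theorem provides, for each real $\alpha$ and each $t>1$, integers $p,q$ with
\[
|q\alpha-p|\le 1/t,\qquad 0<q<t.
\]
One can try to improve it for an unbounded set of $t$, which is the {\sl asymptotic} problem, or for all large $t$, which is the {\sl uniform} problem. The asymptotic theory rests on two results: Khintchine's Theorem for almost all $\alpha$, and Roth's Theorem for algebraic $\alpha$. The uniform counterpart of the first has been studied extensively in recent years. This paper is about the uniform counterpart of the second.

We use the set-up of Kleinbock and Rao \cite{KR1}, which extends that of Andersen and Duke \cite{AD}. Fix $m,n\in\N$, put $d=m+n$, and let $\nu$ be a norm on $\R^d$ with open balls $B_\nu(r)$. Let $\Delta_\nu$ be the least covolume of a lattice which meets $B_\nu(1)$ only at the origin. For $A$ in the space $\mr$ of real $m\times n$ matrices write
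\[
u_A=\begin{bmatrix}I_m&A\\0&I_n\end{bmatrix},\qquad \Lambda_A=u_A\Z^d .
\]
Given a positive function $\psi$, the set $D_\nu(\psi)$ consists of those $A$ for which
\begin{equation}\label{def}
\Lambda_A\cap\begin{bmatrix}\psi(t)I_m&0\\0&tI_n\end{bmatrix}B_\nu\big(\Delta_\nu^{-1/d}\big)\ne\{0\}
\end{equation}
for all large $t$. The critical function is $\psi_{n/m}(t)=t^{-n/m}$. The set $D_\nu(c\psi_{n/m})$ is all of $\mr$ if $c>1$, and is null if $c<1$ \cite[Theorem 3.1]{KR1}. Matrices which belong to it for some $c<1$ are called {\sl $\nu$-Dirichlet-improvable}.

For functions just below the critical one there are zero-one laws. In the supremum norm they are due to Kleinbock and Wadleigh \cite{KW} for $d=2$, and to Kleinbock, Str\"ombergsson and Yu \cite{KSY} and Str\"ombergsson and Yu \cite{SY} in general. For the Euclidean norm, indicated by the subscript $2$, the following is known.

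\begin{thm}[\cite{KR1}, Theorems 1.4 and 1.6]\label{kr}
Let $m=n=1$. Then $D_2(\psi_1)=\R$. If $\psi<\psi_1$ is non-increasing and $t\psi(t)$ is non-decreasing, then $D_2(\psi)$ is conull or null according as $\sum_k\big(\psi_1(k)-\psi(k)\big)$ converges or diverges.
\end{thm}

Consider the functions
\[
\varphi_\e(t):=(1-t^{-\e})\,\psi_{n/m}(t),\qquad \e>0,
\]
and call $A$ {\sl $\nu$-exceptional} if $A\notin D_\nu(\varphi_\e)$ for some $\e>0$. In all the zero-one laws above, the exceptional matrices form a null set. When $m=n=1$ and $\nu$ is the supremum norm, the continued fraction criterion of \cite{KW} shows that an irrational number is exceptional exactly when its irrationality exponent exceeds $2$. So in that case the statement that algebraic numbers are not exceptional is Roth's Theorem.

\medskip\noindent{\bf Questions.}
\begin{itemize}
\item[(i)] For other norms and dimensions, which algebraic matrices are exceptional?
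\item[(ii)] Is $D_\nu(\psi_{n/m})=\mr$?
\end{itemize}
\medskip

The second question was posed for planar norms in \cite[Question (iii)]{KR1} and in general in \cite[Problem 1]{KR2}, where a positive answer is expected. Such an answer is obtained in \cite{KR2} for the supremum norm, for $\ell^p$ norms on $\R^2$, for cylindrical norms when $(m,n)=(2,1)$, and for norms with finitely many critical lattices. Each of these cases uses a description of the densest lattice packings of the unit ball. For large $d$ none is available, even for the Euclidean norm. Our arguments do not require one.

Let $\Alg$ be the field of real algebraic numbers. Call a matrix {\sl algebraic} if its entries are in $\Alg$. Call a norm {\sl algebraic} if its unit ball is a semialgebraic set defined over $\Alg$. Examples are the $\ell^p$ norms with $p$ rational or infinite, and the norms given by polytopes with algebraic vertices. Our main result addresses Question (i).

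\begin{thm}\label{main}
Let $\nu$ be an algebraic norm on $\R^{m+n}$, and let $A\in\mr$ be algebraic. Then $A\in D_\nu(\varphi_\e)$ for every $\e>0$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] $m/n\notin\{\frac12,1,2\}$;
\item[\rm(b)] $m=n=1$, and $A$ is not a quadratic irrational;
\item[\rm(c)] $\{m,n\}=\{1,2\}$, and $1$ together with the two entries of $A$ is not a basis of a cubic field having a complex place.
\end{itemize}
\end{thm}

In particular there are no exceptions for simultaneous approximation of three or more algebraic numbers, or for an algebraic linear form in three or more variables. The exclusions in (b) and (c) are necessary; see Example \ref{sqrt3} and Proposition \ref{cubic}. For the Euclidean norm the answer is complete for all $m$ and $n$.

\begin{thm}\label{eucl}
An algebraic matrix $A\in\mr$ is exceptional for the Euclidean norm if and only if $m=n$, the entries of $A$ lie in one real quadratic field, and $A$ is not Dirichlet-improvable for that norm.
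\end{thm}

Question (ii) concerns all real matrices, but for strictly convex algebraic norms it reduces to algebraic ones.

\begin{thm}\label{critical}
{\rm(a)} If $\nu$ is a strictly convex algebraic norm on $\R^{m+n}$, then $D_\nu(\psi_{n/m})=\mr$. This applies in every dimension to the $\ell^p$ norms with rational $p\in(1,\infty)$.

{\rm(b)} There is a norm $\nu$ on $\R^2$, whose unit circle is $C^\infty$ and has positive curvature, such that $D_\nu(\psi_1)\ne\R$.
\end{thm}

In dynamical terms, $A$ is exceptional when the trajectory of $\Lambda_A$ under a diagonal flow approaches the set of critical lattices at an exponential rate. The Subspace Theorem is known to govern the excursions of an algebraic trajectory to infinity, that is, its short vectors \cite{FW,BS}. But an approach to a critical lattice need not produce a short vector at any time. It produces small values of certain polynomials, about which we know almost nothing. We therefore prove a theorem about all polynomials.

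Let $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$. Let $Y$ be any nonzero real diagonal matrix of trace zero, and put $a_s=\exp(sY)$. Let $U^-$ be the algebraic group of all $u\in\SL_d$ with $a_sua_{-s}\to I$ as $s\to+\infty$. Fix $g\in\SL_d(\Alg)$. A {\sl return sequence} for $g$ is a sequence of pairs $(s_k,\gamma_k)\in\R\times\Gamma$ such that
\[
s_k\to+\infty,\qquad \|a_{s_k}g\gamma_k\|\le e^{o(s_k)} .
\]
The basic example comes from reduced bases of the lattices $a_{s_k}g\Z^d$, at times when these lattices lie in a fixed compact set.

A {\sl rational vector} will mean an element of $V(\Q)$, where $V$ is a finite-dimensional algebraic representation of $\SL_d$ defined over $\Q$. Call such a vector $w$ {\sl bounded} if $\{a_sgw:s\ge0\}$ is bounded. Let $\widetilde L\subset\SL_d$ be the common stabilizer of all bounded rational vectors, and let $L$ be its identity component. Both are algebraic groups over $\Q$.

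\begin{thm}\label{nonlinear}
Suppose that $g\in\SL_d(\Alg)$ has a return sequence. Then there is $u\in U^-(\Alg)$ such that $g_0:=ug$ satisfies $g_0^{-1}a_sg_0\in L$ for all $s$. For any such $u$, any return sequence $(s_k,\gamma_k)$ and any $\e>0$, the following hold.
\begin{itemize}
\item[\rm(a)] Every irreducible component of positive dimension of the Zariski closure of $\{\gamma_k\}$ is invariant under left multiplication by $L$.
\item[\rm(b)] Let $P$ be a polynomial in the matrix entries, with coefficients in $\Alg$, such that $P(a_sh)=e^{\lambda s}P(h)$ for some $\lambda\in\R$ and all $s,h$. Then for all large $k$ either $P$ vanishes identically on $g_0L\gamma_k$, or
\[
|P(a_{s_k}g_0\gamma_k)|\ge e^{-\e s_k}.
\]
\item[\rm(c)] Suppose $L=\SL_d$. Let $P_1,P_2$ be integer polynomials whose common zero set has codimension at least two in $\SL_d$. Then for all large $k$
\[
\gcd\big(P_1(\gamma_k),P_2(\gamma_k)\big)\le e^{\e s_k}.
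\]
\end{itemize}
\end{thm}

Proposition \ref{full} gives a simple criterion for $L=\SL_d$. In that case one can take $u=I$, and every return sequence is Zariski dense. Here is what the theorem says for $d=2$.

\begin{cor}\label{cf}
Let $p_j/q_j$ be the convergents of a real algebraic number $\alpha$ of degree at least three, and let $\theta_j=q_j(q_j\alpha-p_j)$. Let $P\in\Alg[x,y]$ be nonzero, let $P_1,P_2\in\Z[x,y]$ be coprime, and let $\e>0$. Then for all large $j$
\[
|P(\theta_j,\theta_{j-1})|\ge q_j^{-\e}\qquad\text{and}\qquad \gcd\big(P_1(p_j,q_j),P_2(p_j,q_j)\big)\le q_j^{\e}.
\]
\end{cor}

The three parts of Theorem \ref{nonlinear} are noncommutative analogues of three results on $S$-units. These are Laurent's theorem \cite{La}, Evertse's inequality \cite{Ev}, and the gcd bounds of Bugeaud, Corvaja and Zannier \cite{BCZ} and Levin \cite{Le}. Applying the Subspace Theorem to spaces of polynomials of high degree is a method of Corvaja and Zannier \cite{CZ} and of Evertse and Ferretti \cite{EF}, and our proof of (c) follows the pattern of \cite{Le}. The group $\widetilde L$ is a concrete version of the Tannakian group of a semistable filtration of slope zero, in the sense of Faltings and W\"ustholz \cite{FW}; such groups were studied by Fujimori \cite{Fu1,Fu2}. The new point is that this group controls the solutions: the Subspace Theorem forces the ideal of a generic return sequence to define a bounded vector. For earlier applications of the Subspace Theorem to convergents see \cite{Bu,BN}.

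\begin{rem}
Our results rely on the Subspace Theorem and are therefore ineffective. For a general algebraic norm with $d\ge4$ and $m/n\in\{\frac12,1,2\}$ we obtain a necessary condition for being exceptional (Proposition \ref{structure}), but not a list of exceptions. We do not know whether strict convexity can be dropped from Theorem \ref{critical}(a).
\end{rem}

In \S\ref{dyn} we pass to the space of lattices and study the directions tangent to the critical locus. The group $L$ is the subject of \S\ref{group}, and Theorem \ref{nonlinear} is proved in \S\ref{subspace}. Theorems \ref{main} and \ref{eucl} are deduced in \S\ref{fields}, and Theorem \ref{critical} in \S\ref{critfn}. The Appendix constructs a norm with a cubic exception.

\section{Reduction to dynamics and the critical locus}\label{dyn}

Outside \S\ref{group} and \S\ref{subspace} we always take
\begin{equation}\label{flow}
Y=\diag\big(\tfrac1mI_m,-\tfrac1nI_n\big),\qquad F=\{a_s:s\in\R\}.
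\end{equation}
Let $H=\{u_A:A\in\mr\}$. Its transpose is $H_-=U^-(\R)$.

We write {\sl $\Alg$-semialgebraic} for semialgebraic and defined over $\Alg$. The following standard facts can be found in \cite{BCR}.
\begin{itemize}
\item Such sets are stable under projections, and the finite ones consist of algebraic points.
\item The Zariski closure of such a set is defined over $\Alg$ and has the same dimension as the set.
\item A semialgebraic set contains a smooth submanifold of its own dimension.
\item Semialgebraic choice functions exist, and in one variable they are $C^1$ outside a finite set.
\item (\L ojasiewicz's inequality.) If $f$ is a continuous semialgebraic function on a compact semialgebraic set, with zero set $Z\neq\varnothing$, then $\dist(x,Z)^N\le C|f(x)|$ for some $C,N>0$.
\end{itemize}
Note that $F=\{\diag(x^nI_m,x^{-m}I_n):x>0\}$ is $\Alg$-semialgebraic.

For $h\in G$ put
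\[
\delta(h)=\min\{\nu(hv):v\in\Z^d\smallsetminus\{0\}\}.
\]
On a bounded subset of $G$ only finitely many $v$ matter. Hence, if $\nu$ is algebraic, $\delta$ is $\Alg$-semialgebraic on $\{\|h\|\le R\}$ for each $R\in\N$. By Mahler's Compactness Criterion its maximum $\Delta_\nu^{-1/d}$ is attained on such a set, so $\Delta_\nu\in\Alg$. Condition \eqref{def} is unchanged when $\nu$ is rescaled, so we may and do assume that $\Delta_\nu=1$. Then $\delta\le1$, and
\[
\cK:=\{h\in G:\delta(h)=1\}
\]
is the preimage in $G$ of the {\sl critical locus}. A lattice is {\sl admissible} if it meets $B_\nu(1)$ only at $0$. Admissible lattices have covolume at least $1$, with equality exactly for the critical ones.

\begin{prop}\label{dani}
Let $A\in\mr$.
\begin{itemize}
\item[\rm(a)] $A$ is $\nu$-exceptional if and only if there are $c>0$ and $s_k\to+\infty$ with $\delta(a_{s_k}u_A)\ge1-e^{-cs_k}$. This condition is unchanged if $u_A$ is replaced by $uu_A$ with $u\in H_-$.
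\item[\rm(b)] $A\notin D_\nu(\psi_{n/m})$ if and only if $a_su_A\in\cK$ for arbitrarily large $s$.
\item[\rm(c)] $A$ is $\nu$-Dirichlet-improvable if and only if $\limsup_{s\to+\infty}\delta(a_su_A)<1$.
\end{itemize}
\end{prop}

\begin{proof}
This is Dani's correspondence, as in \cite[\S2]{KR1}. The diagonal matrix in \eqref{def} equals $ra_{-s}$, where $r=t^{n/d}\psi(t)^{m/d}$ and $s=\frac{mn}d\log(t/\psi(t))$. Thus \eqref{def} fails exactly when $\delta(a_su_A)\ge r$. For $\psi=c\psi_{n/m}$ we have $r=c^{m/d}$. For $\psi=\varphi_\e$ we have $s=n\log t+o(1)$ and $1-r\asymp e^{-\e s/n}$. In both cases $s$ takes all large values, and the three equivalences follow. For the last assertion of (a), note that $a_sua_{-s}\to I$ exponentially fast and that $\delta(h'h)\ge(1-C\|h'-I\|)\,\delta(h)$.
\end{proof}

The next lemma is all that we need to know about a general critical locus. Its first part is a form of the second-order argument of Swinnerton-Dyer \cite{SD}. No smoothness of $\nu$ is assumed.

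\begin{lem}\label{tangent}
Let $h(\tau)$, $|\tau|<\tau_0$, be a curve in $\cK$ which is differentiable at $0$, and put $W=h'(0)h(0)^{-1}$. Then $\tr(W^2)\le0$. If $\nu$ is strictly convex and $W$ is nilpotent, then $W=0$.
\end{lem}

\begin{proof}
Let $\Lambda=h(0)\Z^d$, and let $v\in\Lambda$ satisfy $\nu(v)=1$. Then
\[
\nu(v+\tau Wv)=\nu\big(h(\tau)h(0)^{-1}v\big)+o(\tau)\ge1+o(\tau).
\]
The left-hand side is a convex function of $\tau$ which equals $1$ at $0$. So it is at least $1$ everywhere. On the remaining nonzero vectors of $\Lambda$, the norm $\nu$ is bounded below by a constant greater than $1$. Hence $\Lambda_\tau=(I+\tau W)\Lambda$ is admissible for small $\tau$. As $\tr W=0$, we get
\[
1\le\det(I+\tau W)=1-\tfrac12\tau^2\tr(W^2)+O(\tau^3),
\]
which proves the first claim.

If $W$ is nilpotent, the determinant equals $1$, so $\Lambda_\tau$ is critical. The vectors of norm $1$ in a critical lattice span $\R^d$. Otherwise a slight compression towards a hyperplane containing them would give an admissible lattice of smaller covolume. If $\nu$ is strictly convex, then $\nu(v+\tau Wv)>1$ whenever $\tau\ne0$ and $Wv\ne0$. So for small $\tau\neq0$ all vectors of norm $1$ in $\Lambda_\tau$ lie in $\ker W$, and $W=0$.
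\end{proof}

\begin{cor}\label{noarc}
Let $\nu$ be strictly convex, let $Z\subset\cK$ be semialgebraic, and let $z\in G$. Let $v$ be a semialgebraic $C^1$ map from an open interval to $H$ or to $H_-$. If $v(\tau)z\in FZ$ for all $\tau$, then $v$ is constant.
\end{cor}

\begin{proof}
Choose $f(\tau)\in F$ semialgebraically so that $h(\tau)=f(\tau)v(\tau)z\in Z$. For all but finitely many $\tau$ we have $h'h^{-1}=cY+N$, where $c\in\R$ and $N=fv'v^{-1}f^{-1}$ is strictly block triangular. Then $\tr\big((cY+N)^2\big)=c^2\tr(Y^2)$. Lemma \ref{tangent} gives first $c=0$ and then $N=0$.
\end{proof}

\section{A rational group attached to an algebraic trajectory}\label{group}

In this section and the next, $Y$ is arbitrary and $g\in\SL_d(\Alg)$ has a return sequence $(s_k,\gamma_k)$. Every representation $V$ is a direct sum of subspaces $V_\lambda$, defined over $\Q$, on which $a_s$ acts by $e^{\lambda s}$. The $\Gamma$-orbit of a rational vector has bounded denominators, so it lies in a lattice.

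\begin{lem}\label{semistable}
If $w$ is a rational vector and $a_sgw\to0$ as $s\to+\infty$, then $w=0$.
\end{lem}

\begin{proof}
The convergence is necessarily exponential. The operators $(a_{s_k}g\gamma_k)^{-1}$ on $V$ have norm at most $e^{o(s_k)}$. Hence $\gamma_k^{-1}w=(a_{s_k}g\gamma_k)^{-1}a_{s_k}gw\to0$. These vectors lie in a lattice, so $w=0$.
\end{proof}

By the descending chain condition, $\widetilde L$ is the stabilizer of finitely many bounded rational vectors. Taking their direct sum, we fix a single bounded rational vector $w_*\in V(\Q)$ whose stabilizer is $\widetilde L$.

The next proposition is the first assertion of Theorem \ref{nonlinear}. Its proof combines a device of Kempf \cite{Ke} with a known fact about limits within an orbit (cf.\ \cite[Theorem 3.3]{BMRT}), for which we include the argument.

\begin{prop}\label{split}
There is $u\in U^-(\Alg)$ such that $(ug)^{-1}a_s(ug)\in L$ for all $s$.
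\end{prop}

\begin{proof}
Let $x=gw_*$. Since $w_*$ is bounded, $x\in x_0+\bigoplus_{\lambda<0}V_\lambda$ for some $x_0\in V_0(\Alg)$, and $a_sx\to x_0$. It suffices to find $u\in U^-(\Alg)$ with $ux=x_0$. Indeed, the connected group $\{(ug)^{-1}a_s(ug)\}$ then fixes $w_*$.

We first show that $x_0$ belongs to the orbit $\mathcal O=\SL_d(\CC)w_*$. If not, it lies in $\partial\mathcal O=\overline{\mathcal O}\smallsetminus\mathcal O$, which is a closed invariant subvariety defined over $\Q$. Choose a rational polynomial on $V$ which vanishes on $\partial\mathcal O$ but not at $w_*$. Its translates span a finite-dimensional representation $E$ defined over $\Q$. Evaluation gives an equivariant polynomial map $\Phi:V\to E^*$ which vanishes on $\partial\mathcal O$. Then $\Phi(w_*)$ is a nonzero rational vector, and
\[
a_sg\Phi(w_*)=\Phi(a_sx)\to\Phi(x_0)=0 .
\]
This contradicts Lemma \ref{semistable}.

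The orbit $\mathcal O$ is locally closed, so the map $c\mapsto cx_0$ from $\SL_d(\CC)$ onto $\mathcal O$ is open. Hence for large $s$ we have $a_sx=cx_0$ with $c$ close to $I$. Write $c=vp$, where $v\in U^-(\CC)$ and $p$ lies in the opposite parabolic subgroup. Then $v^{-1}a_sx=px_0$. The left-hand side lies in $x_0+\bigoplus_{\lambda<0}V_\lambda$ and the right-hand side in $\bigoplus_{\lambda\ge0}V_\lambda$. So both equal $x_0$, and $u=a_{-s}v^{-1}a_s\in U^-(\CC)$ solves $ux=x_0$.

This equation has coefficients in $\Alg$, so it has a solution $u_1\in U^-(\overline\Q)$. The complex conjugate $\bar u_1$ is also a solution. The unipotent element $z=\bar u_1u_1^{-1}$ fixes $x_0$, and hence so does $z^{1/2}=\exp(\frac12\log z)$. Since $\bar z=z^{-1}$, the solution $u=z^{1/2}u_1$ satisfies $\bar u=z^{-1/2}zu_1=u$.
\end{proof}

From now on we fix any such $u$ and write
\[
g_0=ug,\qquad b_s=g_0^{-1}a_sg_0\in L,\qquad Y_0=g_0^{-1}Yg_0,\qquad \fl=\Lie(L).
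\]
We have $g_0b_s=(a_sua_{-s})a_sg$ and $a_sua_{-s}\to I$. So $a_sg$ may be replaced by $b_s$ in the definitions of bounded vectors and return sequences, and in Lemma \ref{semistable}.

\begin{lem}\label{tracezero}
If $E\subset\Q^d$ is an $L$-invariant subspace, then $Y_0$ has trace zero on $E\otimes\R$.
\end{lem}

\begin{proof}
Let $\chi$ be the determinant of $L$ on $E$. It is a character defined over $\Q$. The stabilizer of a vector is an observable subgroup, and so is its identity component. This means that every finite-dimensional representation of $L$ embeds into one of $\SL_d$ (\cite{BHM}, see also \cite[\S2]{Gr}). All representations of $\SL_d$ can be defined over $\Q$, and the eigenspace of a $\Q$-character of $L$ is then defined over $\Q$. So there are nonzero rational vectors on which $L$ acts by $\chi$ and by $\chi^{-1}$. By Lemma \ref{semistable}, neither $\chi(b_s)$ nor $\chi(b_s)^{-1}$ tends to $0$. Hence $\chi(b_s)=1$.
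\end{proof}

Now let $Y$ be as in \eqref{flow} and $g=u_A$. The group $H_-$ preserves $\{0\}\times\R^n$, so the $(-\frac1n)$-eigenspace of $Y_0$ is
\[
E_A:=\{(-Aq,q):q\in\R^n\}.
\]
By Lemma \ref{tracezero}, on every nonzero invariant rational subspace the two eigenvalues of $Y_0$ have multiplicities in the ratio $m:n$. In particular,
\begin{equation}\label{irred}
\text{if $\gcd(m,n)=1$, then $L$ acts irreducibly on $\Q^d$.}
\end{equation}

\begin{prop}\label{full}
Let $\gcd(m,n)=1$, and let $A$ be an algebraic matrix such that $u_A$ has a return sequence. If no non-scalar rational matrix preserves $E_A$, then $L=\SL_d$.
\end{prop}

\begin{proof}
By \eqref{irred}, $L$ is reductive. Its commutant is defined over $\Q$ and preserves $E_A$, so it consists of scalars. The group $\CC^\times L$ contains all the maps which are scalar on the $\frac1m$-eigenspace of $Y_0$ and trivial on the other eigenspace. By a theorem of Serre \cite[Proposition 5]{Se}, a connected reductive group with scalar commutant which contains such maps, for a decomposition into summands of coprime dimensions, is $\GL_d$. Taking commutators gives $L=\SL_d$.
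\end{proof}

\section{A nonlinear Subspace Theorem}\label{subspace}

Our only Diophantine input is Schmidt's theorem.

\begin{thm}[\cite{Sc}, Chapter VI]\label{schmidt}
Let $N\ge2$, let $\ell_1,\dots,\ell_N$ be linearly independent linear forms in $N$ variables with algebraic coefficients, and let $\eta>0$. Then the nonzero $x\in\Z^N$ with $\prod_i|\ell_i(x)|<\|x\|^{-\eta}$ lie in finitely many proper subspaces of $\Q^N$.
\end{thm}

Let $\cM\subset\SL_d$ be a closed irreducible subvariety. Call $(\gamma_k)$ {\sl generic in} $\cM$ if $\cM$ is its Zariski closure and each nonzero element of $\Q[\cM]$ vanishes at $\gamma_k$ for only finitely many $k$. Here $\cM$ is defined over $\Q$, being the closure of a set of rational points.

Every sequence has a generic subsequence: take a minimal closed set containing $\gamma_k$ for infinitely many $k$. Also, if $\cM$ is a component of positive dimension of the Zariski closure of $\{\gamma_k\}$, then some subsequence is generic in $\cM$. This follows by a diagonal argument, since $\Q[\cM]$ is countable.

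\begin{lem}\label{product}
Let $(s_k,\gamma_k)$ be a return sequence with $(\gamma_k)$ generic in $\cM$. Let $J\subset\Q[\cM]$ be a subspace of finite dimension $N\ge1$. Let $q_k\in\N$ be such that, for each $f\in J$, the numbers $f(\gamma_k)/q_k$ have bounded denominators. (The choice $q_k=1$ is always allowed.) Then every basis $f_1,\dots,f_N$ of $J\otimes\Alg$ satisfies
\[
\prod_{i=1}^N|f_i(\gamma_k)|\ge q_k^N\,e^{-o(s_k)}.
\]
\end{lem}

\begin{proof}
Choose a basis $\phi_1,\dots,\phi_N$ of $J$ such that the vectors $x_k=\big(\phi_i(\gamma_k)/q_k\big)_i$ are integral. Then $f_i(\gamma_k)=q_k\ell_i(x_k)$ for independent linear forms $\ell_i$ over $\Alg$, and $\|x_k\|\le e^{Cs_k}$ for some $C$ and all large $k$. By genericity, each proper subspace of $\Q^N$ contains $x_k$ for only finitely many $k$. This settles the case $N=1$. For $N\ge2$ and any $\eta>0$, Theorem \ref{schmidt} gives $\prod_i|\ell_i(x_k)|\ge e^{-C\eta s_k}$ for all large $k$.
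\end{proof}

Let $R_D\subset\Q[\SL_d]$ be the space of functions given by polynomials of degree at most $D$ in the matrix entries. It is a representation of $\SL_d$ under $(c\cdot f)(x)=f(c^{-1}x)$. Since $g_0$ is algebraic, $R_D\otimes\Alg$ has a basis $f_1,\dots,f_M$ with $b_s\cdot f_i=e^{\lambda_is}f_i$. We have
\begin{equation}\label{sum}
\sum_{i=1}^M\lambda_i=0,\qquad |\lambda_i|\le D\|Y\|,
\end{equation}
the first because $\SL_d$ has no nontrivial characters. Put $y_k=b_{s_k}\gamma_k$, so that $\|y_k\|\le e^{o(s_k)}$. Then
\begin{equation}\label{size}
f_i(\gamma_k)=e^{\lambda_is_k}f_i(y_k),\qquad |f_i(y_k)|\le e^{o(s_k)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{nonlinear}]
The element $u$ was constructed in Proposition \ref{split}.

(a) We show that $L\cM=\cM$ whenever a subsequence of $(\gamma_k)$ is generic in $\cM$. Pass to that subsequence. Let $\mathcal I_D\subset R_D$ be the subspace of functions vanishing on $\cM$, and let $r=\dim\mathcal I_D$. Let $\Omega\in\bigwedge^rR_D$ be the exterior product of a basis of $\mathcal I_D$. This is a rational vector. Expand it as
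\[
\Omega=\sum_{|S|=r}\Omega_S\bigwedge_{i\in S}f_i,\qquad S\subset\{1,\dots,M\}.
\]
The coefficient $\Omega_S$ is nonzero exactly when the $f_i$ with $i\notin S$ form a basis of $(R_D/\mathcal I_D)\otimes\Alg$. For such $S$, Lemma \ref{product} with $J=R_D/\mathcal I_D$ and \eqref{size} give
\begin{equation}\label{key}
e^{-o(s_k)}\le\prod_{i\notin S}|f_i(\gamma_k)|=\exp\Big(s_k\sum_{i\notin S}\lambda_i\Big)\prod_{i\notin S}|f_i(y_k)|.
\end{equation}
The last product is at most $e^{o(s_k)}$. Therefore $\sum_{i\notin S}\lambda_i\ge0$, and by \eqref{sum} we get $\sum_{i\in S}\lambda_i\le0$.

This holds for every $S$ with $\Omega_S\neq0$, so $\Omega$ is a bounded rational vector. By definition, $L$ fixes $\Omega$. Hence $L$ preserves $\mathcal I_D$. As $D$ is arbitrary, $L$ preserves $\cM$. Since $b_s\in L$ fixes $\Omega$, we also obtain
\begin{equation}\label{exact}
\sum_{i\notin S}\lambda_i=0\quad\text{whenever }\Omega_S\ne0 .
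\end{equation}

(b) Suppose that both alternatives fail along a subsequence. We may assume that it is generic in some $\cM$. The function $f(x)=P(g_0x)$ is an eigenfunction of $b_s$. It does not vanish identically on $\cM$, because $L\gamma_k\subset\cM$. Take $D\ge\deg P$ and choose the eigenbasis so that $f_1=f$. Since $f_1\notin\mathcal I_D\otimes\Alg$, there is a set $S$ with $1\notin S$ and $\Omega_S\ne0$. By \eqref{key} and \eqref{exact},
\[
\prod_{i\notin S}|f_i(y_k)|\ge e^{-o(s_k)}.
\]
Each factor is at most $e^{o(s_k)}$, so each is at least $e^{-o(s_k)}$. But $f_1(y_k)=P(a_{s_k}g_0\gamma_k)$, a contradiction.

(c) By the proof of (a), no proper subvariety of $\SL_d$ contains $\gamma_k$ for infinitely many $k$. So $(\gamma_k)$ is generic in $\SL_d$, and $q_k=\gcd\big(P_1(\gamma_k),P_2(\gamma_k)\big)$ is a positive integer for large $k$. Let $J$ be the intersection of $R_D$ with the ideal $(P_1,P_2)\subset\Q[\SL_d]$, and let $N=\dim J$. The growth of Hilbert functions gives
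\[
M\asymp D^{d^2-1},\qquad M-N=O(D^{d^2-3})\qquad(D\to\infty).
\]
Order the eigenbasis so that $\lambda_1\le\dots\le\lambda_M$. By Gaussian elimination there are a set $S$ of $N$ indices and a basis $(\tilde f_i)_{i\in S}$ of $J\otimes\Alg$ such that $\tilde f_i$ is a combination of $f_1,\dots,f_i$. Lemma \ref{product}, \eqref{size} and \eqref{sum} yield
\[
N\limsup_{k\to\infty}\frac{\log q_k}{s_k}\le\sum_{i\in S}\lambda_i=-\sum_{i\notin S}\lambda_i\le(M-N)D\|Y\|.
\]
So the upper limit is $O(1/D)$, and we let $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cf}]
Take $m=n=1$, $g=u_\alpha$ and $s_j=\log q_j$. Let $\gamma_j\in\Gamma$ have columns $(-p_j,q_j)$ and $\pm(-p_{j-1},q_{j-1})$. The entries of $h=a_{s_j}g\gamma_j$ have absolute value at most $1$, so this is a return sequence. Since $\deg\alpha\ge3$, the line $E_\alpha$ is not an eigenline of a non-scalar rational matrix. So $L=\SL_2$ by Proposition \ref{full}, and we take $u=I$.

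We have $\theta_j=h_{11}h_{21}$ and $\theta_{j-1}=h_{12}h_{22}$. These two polynomials in $h$ are invariant under the flow and algebraically independent on $\SL_2$. So Theorem \ref{nonlinear}(b) gives the first inequality. The common zeros of $P_1,P_2$ allow only finitely many first columns, so Theorem \ref{nonlinear}(c) gives the second.
\end{proof}

\section{From the critical locus to number fields}\label{fields}

Let $\nu$ be an algebraic norm and let $A$ be an algebraic $\nu$-exceptional matrix. Take $s_k$ as in Proposition \ref{dani}(a). By Mahler's Criterion there are $\gamma_k\in\Gamma$ such that $a_{s_k}u_A\gamma_k$ is bounded. This is a return sequence for $g=u_A$, and we use the notation of \S\ref{group}. The elements $h_k=a_{s_k}g_0\gamma_k$ are bounded, and after decreasing $c$ we have, for large $k$,
\begin{equation}\label{close}
\delta(h_k)\ge1-e^{-cs_k}.
\end{equation}

The vectors $\gamma_k^{-1}w_*=h_k^{-1}a_{s_k}g_0w_*$ are bounded and lie in a lattice. So the $\gamma_k$ lie in finitely many cosets $\widetilde L\gamma$. After passing to a subsequence we may assume that
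\begin{equation}\label{coset}
\gamma_k\in L\gamma\quad\text{for all $k$ and a fixed }\gamma\in\Gamma.
\end{equation}
Thus all $h_k$ lie in $O:=g_0L(\R)\gamma$. This is an $F$-invariant real algebraic manifold over $\Alg$, of dimension $l=\dim L$. Choose $R\in\N$ with $\|h_k\|\le R$ for all $k$, and put
\[
Z=\{h\in O\cap\cK:\|h\|\le R\}.
\]
This set is compact and $\Alg$-semialgebraic, and it contains the limit points of $(h_k)$.

\begin{lem}\label{codim}
$\dim Z\ge l-1$.
\end{lem}

\begin{proof}
Otherwise $\dim FZ<l$. Then some polynomial $P$ over $\Alg$ vanishes on $FZ$ but not identically on $O$. Group its monomials to write $P=\sum_\lambda P_\lambda$, where $P_\lambda(a_sh)=e^{\lambda s}P_\lambda(h)$. Since $FZ$ is $F$-invariant, each $P_\lambda$ vanishes on it. So we may assume that $P=P_\lambda$.

By \eqref{close} and \L ojasiewicz's inequality for $1-\delta$ on $\{h\in O:\|h\|\le R\}$, there is $c'>0$ such that
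\[
|P(h_k)|\ll\dist(h_k,Z)\ll e^{-c's_k}.
\]
But $P$ does not vanish identically on $g_0L\gamma_k=g_0L\gamma$. This contradicts Theorem \ref{nonlinear}(b).
\end{proof}

Choose a smooth $(l-1)$-dimensional submanifold $Z_1\subset Z$ and a point $h_*\in Z_1$. Then
\begin{equation}\label{hyperplane}
\ft:=(T_{h_*}Z_1)\,h_*^{-1}
\end{equation}
is a hyperplane in $g_0\fl_\R g_0^{-1}$. By Lemma \ref{tangent}, $\tr(W^2)\le0$ on $\ft$. Hence the form $\tr(W^2)$ is not positive definite on any two-dimensional subspace of $\fl_\R$. This is a strong restriction on $L$.

Choose a composition series of the $L$-module $\Q^d$, and let $E_1\subset\Q^d$ be its first nonzero term. Identify the direct sum of the composition factors with $\Q^d$. For $W\in\fl_\R$ let $W^\flat$ be the induced operator on this sum, and let $\fl^\flat$ be the image of $\fl$. Passing from $W$ to $W^\flat$ preserves eigenvalues and their multiplicities.

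\begin{prop}\label{structure}
{\rm(a)} The element $Y_0^\flat$ is central in $\fl^\flat_\R$. Every element of $\fl^\flat_\R$ whose eigenvalues are all real is a multiple of $Y_0^\flat$.

{\rm(b)} The $\frac1m$-eigenspace of $Y_0$ in $E_1\otimes\R$ is not defined over $\Q$.

{\rm(c)} $u\ne I$.
\end{prop}

\begin{proof}
(a) The image of $L$ acts completely reducibly on the sum of the factors. By Mostow's theorem \cite{Mo}, it is stable under transposition with respect to some inner product. Thus $\fl^\flat_\R=\fk\oplus\fp$, where $\fk$ consists of skew-symmetric operators and $\fp$ of symmetric ones. The trace form is negative definite on $\fk$ and positive definite on $\fp$. So $\dim\fp\le1$, and equality holds because $\tr(Y_0^2)>0$.

Let $T$ span $\fp$. For $W\in\fk$ we have $[W,T]\in\fp$ and $\tr([W,T]T)=0$. So $[W,T]=0$, and $T$ is central. If $W+xT$ has real eigenvalues, where $W\in\fk$ and $x\in\R$, then so does $W$, and hence $W=0$. This applies in particular to $Y_0^\flat$, and (a) follows.

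(b) By (a), this eigenspace is $\fl$-invariant. By Lemma \ref{tracezero} it is neither zero nor all of $E_1\otimes\R$. Since $E_1$ is irreducible, it cannot be defined over $\Q$.

(c) If $u=I$, the $\frac1m$-eigenspace of $Y_0$ in $\R^d$ is $u_A^{-1}(\R^m\times\{0\})=\R^m\times\{0\}$. Its intersection with $E_1\otimes\R$ is defined over $\Q$, contrary to (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the assumption that $A$ is exceptional, and show that none of (a), (b), (c) holds. Write $Y_0^\flat=\frac1m\Pi-\frac1n(I-\Pi)$, where $\Pi$ is a projection of rank $m$ with entries in $\Alg$. By Proposition \ref{structure}(b), $\Pi$ is not rational. Choose a Galois automorphism $\sigma$ with $\sigma\Pi\ne\Pi$.

The center of $\fl^\flat$ is defined over $\Q$. So its complexification contains all Galois conjugates of $Y_0^\flat$, and these commute with each other. The sum of $\sigma Y_0^\flat$ and its complex conjugate therefore lies in $\fl^\flat_\R$ and has real eigenvalues. By Proposition \ref{structure}(a) it is a multiple of $Y_0^\flat$. Consequently
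\begin{equation}\label{proj}
\sigma\Pi+\overline{\sigma\Pi}=a\Pi+b(I-\Pi)
\end{equation}
for some numbers $a,b$. The left-hand side is a sum of two commuting projections, so $a,b\in\{0,1,2\}$. Taking traces gives
\[
(2-a)m=bn.
\]
If $b=0$, then $a=2$, and \eqref{proj} forces $\sigma\Pi=\Pi$. So both $b$ and $2-a$ belong to $\{1,2\}$, and $m/n\in\{\frac12,1,2\}$.

Now let $d=2$ or $3$. By \eqref{irred} we have $E_1=\Q^d$ and $\fl^\flat=\fl$. By Schur's Lemma, the $\Q$-algebra $K$ generated by the center of $\fl$ is a field. Its degree divides the prime $d$, and $K\otimes\R$ contains the non-scalar matrix $Y_0$. So $[K:\Q]=d$.

The space $\CC^d$ is the sum of $d$ eigenlines of $K$, one for each embedding of $K$, and the Galois group permutes them as it permutes the embeddings. One eigenspace of $Y_0$ is a single real eigenline, which corresponds to a real embedding $\iota$. The other eigenspace is the sum of the remaining lines. Both are thus defined over $\iota(K)$. One of them is $E_A$, so the entries of $A$ lie in $\iota(K)$. Together with $1$ they are linearly independent over $\Q$, since otherwise $a_s\Lambda_A$ would diverge. So they form a basis of $\iota(K)$. For $d=2$ this says that $A$ is a quadratic irrational.

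For $d=3$ the trace equation gives $(a,b)=(0,1)$ or $(1,2)$. So the left-hand side of \eqref{proj} has the eigenvalue $1$, which means that $\sigma\Pi$ is not real. Its entries lie in $\sigma\iota(K)$, and hence $K$ has a complex place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eucl}]
Let $\nu$ be Euclidean and let $A$ be algebraic and exceptional. By Proposition \ref{dani}, $A$ is not Dirichlet-improvable. By a theorem of Korkine and Zolotareff (see \cite[Chapter 3]{Ma}), there are finitely many critical lattices up to isometry, and their Gram matrices are proportional to rational ones. So $h^th$ takes finitely many values on $Z$. Hence the hyperplane $\ft$ in \eqref{hyperplane} consists of skew-symmetric matrices.

Put $h_0=h_*\gamma^{-1}\in g_0L(\R)$ and $Q=h_0^th_0$. The algebra $\fk_0=\fl_\R\cap\mathfrak{so}(Q)$ is defined over $\Q$. It contains $h_0^{-1}\ft h_0$ but not $Y_0$, so it has codimension one in $\fl_\R$. The trace form is negative definite on $\fk_0$. Therefore the orthogonal complement of $\fk_0$ in $\fl_\R$ is a complementary line, spanned by a rational matrix $T$. This line is normalized by $\fk_0$, whose elements act with purely imaginary eigenvalues. So $[\fk_0,T]=0$.

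Write $Y_0=W+xT$ with $W\in\fk_0$. Then $W$ commutes with $Y_0$. The number $\tr(W^2)=\tr(WY_0)$ is thus both real and purely imaginary, and so $W=0$. Hence $Y_0$ is a multiple of the rational matrix $T$. The minimal polynomial of $T$ is quadratic with real roots, and it is irreducible by Proposition \ref{structure}(b). So the two eigenvalues have the same multiplicity, that is, $m=n$. The eigenspace $E_A$ is defined over the real quadratic field which they generate, and so is $A$.

Conversely, suppose that $m=n$, that $A$ has entries in a real quadratic field $K$, and that $A$ is not Dirichlet-improvable. Let $E'$ be the Galois conjugate of $E_A$. The space $E_A\cap E'$ is rational. It must be zero, since otherwise $a_s\Lambda_A$ would diverge. So $u_AE'$ is a complement to $\{0\}\times\R^n$, and some $v\in H_-$ maps it to $\R^n\times\{0\}$. Then $(vu_A)^{-1}a_s(vu_A)$ acts by $e^{s/n}$ on $E'$ and by $e^{-s/n}$ on $E_A$.

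If $e^{s/n}>1$ is a unit of norm one in $K$, this matrix is rational, has determinant one and has an integral characteristic polynomial. So one of its powers lies in $\Gamma$, and the trajectory $a_sv\Lambda_A$ is periodic. By Proposition \ref{dani}(c), the periodic function $\delta(a_svu_A)$ has upper limit $1$, so it attains the value $1$. By Proposition \ref{dani}(a), $A$ is exceptional.
\end{proof}

\begin{exmp}\label{sqrt3}
The number $\sqrt3$ is exceptional for the Euclidean norm. Its periodic trajectory consists of the lattices whose Gram forms are proportional to
\[
x(p-q\sqrt3)^2+x^{-1}(p+q\sqrt3)^2,\qquad x>0.
\]
For $x=2+\sqrt3$ this is $4(p^2-3pq+3q^2)$, a Gram form of the hexagonal lattice.
\end{exmp}

\section{Dirichlet's Theorem at the critical function}\label{critfn}

\begin{proof}[Proof of Theorem \ref{critical}{\rm(a)}]
Suppose that $A\notin D_\nu(\psi_{n/m})$. Then $a_{s_k}u_A\in\cK$ for some $s_k\to+\infty$. For $R\in\N$ put $\cK_R=\{h\in\cK:\|h\|\le R\}$.

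We first show that $A$ is algebraic. If $R$ is large, $A$ belongs to the $\Alg$-semialgebraic set $\{B\in\mr:u_B\in F\cK_R\}$. By Corollary \ref{noarc} this set contains no non-constant semialgebraic $C^1$ arc. So it is finite, and its points are algebraic.

Thus $A$ is algebraic and exceptional, and \S\ref{fields} applies with the given times $s_k$. Enlarge $R$ so that $a_{s_k}u_A\gamma_k\in\cK_R$ for all $k$. The $\gamma_k$ take infinitely many values. By \eqref{coset} and Theorem \ref{nonlinear}(a) they are Zariski dense in $L\gamma$. Hence the semialgebraic set
\[
\{x\in L(\R):u_Ax\gamma\in F\cK_R\}
\]
is Zariski dense in $L$, and so it has an interior point $x_1$ in $L(\R)$.

Put $z=g_0x_1\gamma$. For all small $\tau$ we have $u^{-1}a_\tau z=u_Ab_\tau x_1\gamma\in F\cK_R$. Write $u=I+N$ and multiply by $a_{-\tau}$. This gives
\[
\big(I-e^{(\frac1m+\frac1n)\tau}N\big)z\in F\cK_R\quad\text{for all small }\tau.
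\]
By Proposition \ref{structure}(c), $N\ne0$. So $F\cK_R$ contains a non-degenerate segment of $H_-z$, which contradicts Corollary \ref{noarc}.
\end{proof}

For part (b) we use the classical description, going back to Reinhardt and Mahler, of a convex domain by a family of inscribed hexagons. See \cite{KRS} for other constructions of planar critical loci.

\begin{proof}[Proof of Theorem \ref{critical}{\rm(b)}]
Let $\Lambda$ be a unimodular hexagonal lattice, let $v$ be one of its shortest vectors, and let $R_\theta$ be the rotation by $\theta$. Let $\kappa:\R\to\SL_2(\R)$ be smooth, $\frac\pi3$-periodic and close to $I$ in the $C^2$ norm. Then $\theta\mapsto\kappa(\theta)R_\theta v$ is a smooth, centrally symmetric, simple closed curve of positive curvature. Let $\nu$ be the norm having it as unit circle.

We claim that all the lattices $\Lambda(\theta)=\kappa(\theta)R_\theta\Lambda$ are critical for $\nu$. By \cite[\S V.8.3]{Ca}, every critical lattice has a basis $p,q$ such that $p$, $q$ and $q-p$ lie on the unit circle, and every lattice with such a basis is admissible. A strictly convex curve meets its translate by $p$ in at most two points, which here are $q$ and $p-q$. So such a lattice is determined by $p$. For $p=\kappa(\theta)R_\theta v$ we can take $q=\kappa(\theta)R_{\theta+\pi/3}v$, by the periodicity of $\kappa$. Thus the lattices in question are exactly the $\Lambda(\theta)$. They all have covolume one, and the claim follows.

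Now take $\alpha$ such that $\{a_s\Lambda_\alpha:s>0\}$ is dense; almost every $\alpha$ will do \cite[Proposition 3.2]{KR1}. Choose smooth functions $\beta_j$ with disjoint compact supports in $(0,\frac\pi3)$, and points $\theta_j$ with $\beta_j(\theta_j)=1$. Extend the $\beta_j$ periodically. Given $\eta>0$, density provides $s_j\ge j$ and $W_j\in\mathfrak{sl}_2(\R)$ with
\[
a_{s_j}\Lambda_\alpha=\exp(W_j)R_{\theta_j}\Lambda,\qquad \|W_j\|\,\|\beta_j\|_{C^{j+2}}\le2^{-j}\eta .
\]
For small $\eta$ the map $\kappa=\exp\big(\sum_j\beta_jW_j\big)$ has the required properties. For the resulting norm, $a_{s_j}\Lambda_\alpha=\Lambda(\theta_j)$ is critical for every $j$. By Proposition \ref{dani}(b), $\alpha\notin D_\nu(\psi_1)$.
\end{proof}

\section{Appendix: A norm with a cubic exception}

\begin{prop}\label{cubic}
Let $\{m,n\}=\{1,2\}$. There are an algebraic norm $\nu$ on $\R^3$ and an algebraic matrix $A\in\mr$ which is $\nu$-exceptional.
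\end{prop}

\begin{proof}
We show that every lattice near the densest sphere packing lattice is critical for some body of revolution with a fixed axis. Then we choose the lattice to come from a cubic field. In this proof norms are not normalized, and critical means admissible of least covolume. The Euclidean norm is denoted by $|\cdot|$.

Let $\Lambda_0$ be the face-centered cubic lattice of minimum $1$, in its standard position, and let $S$ be its set of twelve unit vectors. By Gauss' theorem, $\Lambda_0$ is the only critical lattice of the Euclidean ball up to isometry. Choose an algebraic unit vector $e$ with two properties:
\begin{itemize}
\item the functional $\langle e,\cdot\rangle$ is injective on $\Lambda_0$;
\item $|\rho^te|\ne1$ for each of the finitely many non-orthogonal linear maps $\rho$ with $\rho S\subset S$.
\end{itemize}
The first holds for a dense set of algebraic unit vectors, and the second on a dense open subset of the sphere. Let $R_\theta$ be the rotations about $e$. For $z\in\GL_3(\R)$ near $I$ put
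\[
\nu_z(x)=\max\Big\{\tfrac9{10}|x|,\ \max_{v\in S,\ \theta\in\R}\frac{\langle x,R_\theta zv\rangle}{|zv|^2}\Big\}.
\]
This norm is invariant under all isometries fixing $e$, and it is algebraic if $z$ is. The lattice $z\Lambda_0$ is admissible for it, because $\nu_z(zv)\ge1$ for $v\in S$ and the other nonzero vectors of $\Lambda_0$ have length at least $\sqrt2$. We claim that $z\Lambda_0$ is critical for $\nu_z$ when $z$ is close to $I$.

First take $z=I$. Since $\nu_I\le|\cdot|$ and $\Lambda_0$ is admissible, every critical lattice of $\nu_I$ has the form $k\Lambda_0$, with $k$ orthogonal and $\nu_I(kv)=1$ for all $v\in S$. The last condition gives a map $\rho:S\to S$ with $\langle e,kv\rangle=\langle e,\rho v\rangle$. By the first property of $e$, this map respects integer linear relations. So it extends to a linear map, and $\rho^te=k^{-1}e$. By the second property $\rho$ is orthogonal, and thus an automorphism of $\Lambda_0$. Hence $k\Lambda_0=k\rho^t\Lambda_0$, where the isometry $k\rho^t$ fixes $e$.

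As $z\to I$, the critical lattices of $\nu_z$ stay in a compact set and accumulate only at critical lattices of $\nu_I$. So, after applying an isometry fixing $e$, any of them has the form $z'\Lambda_0$ with $z'$ close to $I$. Distinct $v,v'\in S$ have different heights along $e$, and so $\max_\theta\langle v,R_\theta v'\rangle<1$. Therefore, in the maximum defining $\nu_z(z'v)$, only the terms indexed by $v$ can reach $1$. Admissibility then implies
\[
|z'v|\ge|zv|\quad\text{for all }v\in S.
\]
The six values $v^tQv$, $\pm v\in S$, are linear coordinates on the space of symmetric matrices $Q$. Since $\sum_{v\in S}vv^t=4I$, the determinant has positive partial derivatives in all these coordinates near $Q=I$. Comparing $z'^tz'$ with $z^tz$ gives $|\det z'|\ge|\det z|$, which proves the claim.

Apply an algebraic rotation so that $e$ spans the one-dimensional eigenspace of $Y$. Then $R_\theta$ commutes with $F$. Identify $\R^3=\R e\oplus e^\perp$ with $\R\times\CC$, and embed in it a cubic field $K$ having a complex place. Since $K$ is dense, we can choose an algebraic $z$ near $I$ such that $\Lambda=z\Lambda_0\subset K$. Some unit of $K$ of infinite order and norm one preserves $\Lambda$. This gives $s_0>0$ and $\theta_0$ with $a_{s_0}\Lambda=R_{\theta_0}\Lambda$. So $a_{js_0}\Lambda=R_{j\theta_0}\Lambda$ is critical for $\nu_z$ for every $j\in\N$.

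Order a basis of $\Lambda$ so that its upper left $m\times m$ minor is nonzero. We can then write $\Lambda=cuu_A\Z^3$, where $c$ is block diagonal, $u\in H_-$, and $c,u,A$ are algebraic. The matrix $c$ commutes with $F$. So all the lattices $a_{js_0}u\Lambda_A$ are critical for the algebraic norm $\nu=\nu_z\circ c$. By Proposition \ref{dani}(a), $A$ is $\nu$-exceptional.
\end{proof}

\end{document}
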